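\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\newtheorem{TT}[theorem]{Tree Theorem}
\newtheorem*{main}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cZ{\mathcal Z}
\def\bN{\mathbf N}
\def\bP{\mathbf P}
\def\bU{\mathbf U}
\def\hot{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{The length of Bousfield's localization tower for a free group}
\author{Claude}
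\date{Autonomous unpublished manuscript}

\begin{abstract}
Bousfield builds the $H\Z$-localization of a group as a transfinite tower. We determine where this tower stops for a non-cyclic free group: its length is exactly $\omega^\omega$. The same holds over every subring of $\Q$, and for every group whose second homology vanishes and whose first homology is torsion-free of rank at least two. The main step is the upper bound. We prove it in a stronger form: each finitely generated subgroup of the localization embeds in stage $\omega^n$ of the tower for some finite $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a subring of $\Q$. A. K. Bousfield's $HR$-localization $G\to E^R(G)$ records what homology localization of spaces does to the fundamental group~\cite{Bou75,Bou77}. He constructs it as the last stage of a transfinite tower, whose stages are the quotients of $E^R(G)$ by the terms $\gamma^R_\alpha$ of its lower $R$-central series. For finitely generated $G$, stage $\omega$ is the $R$-nilpotent completion. The least ordinal $\alpha$ with $\gamma^R_\alpha(E^R(G))=1$ is the \emph{$HR$-length} of $G$. It measures how much the localization sees beyond nilpotent quotients.

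The transfinite part of the tower cannot be read off from $G$. R. Mikhailov and K. E. Orr found groups with $\gamma_\omega(G)\ne\gamma_{\omega+1}(G)=1$ in which localization kills all of $\gamma_\omega(G)$~\cite{MO13}. In the other direction, a non-cyclic free group is residually nilpotent, while Bousfield showed that its $H\Z$-localization is not~\cite{Bou77}.

\begin{ques}\label{ques}
What is the $HR$-length of a non-cyclic free group?
\end{ques}

S. O. Ivanov and Mikhailov, who call this ordinal a mystery, showed that it is at least $\omega+2$ for $R=\Z$~\cite{IM18} and greater than $\omega$ for $R=\Q$~\cite{IM19}. They later raised both bounds to $\omega+\omega$~\cite{IM21}. We know of no earlier bound from above by a countable ordinal. Our main theorem answers Question~\ref{ques}.

\begin{main}
Let $R$ be a subring of $\Q$. Let $G$ be a non-cyclic free group or, more generally, a group such that $H_2(G;R)=0$ and $H_1(G;R)$ is torsion-free of rank at least two. Put $E=E^R(G)$. Then
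\begin{enumerate}
\item every finitely generated subgroup of $E$ meets $\gamma^R_{\omega^n}(E)$ trivially for some finite $n$, and so $\gamma^R_{\omega^\omega}(E)=1$;
\item $\gamma^R_{\omega^n}(E)\neq1$ for every finite $n$.
\end{enumerate}
In particular, the $HR$-length of $G$ is exactly $\omega^\omega$.
\end{main}

The substance of the theorem is (1). To prove it, we replace Bousfield's tower by a sequence of quotients $G_1\leftarrow G_2\leftarrow\cdots$ of a countable subgroup of $E$. The lower central series of $G_n$ has length at most $\omega^{2n}$, and each map is zero on second homology. The nilpotent quotients of a free group share the last property, and yet their inverse limit has uncountable second homology. Our sequence avoids this because it carries a rank. The rank of a finite set is bounded by its cardinality, and goes up whenever a relation among its elements is broken. So each finitely generated subgroup of $\varprojlim G_n$ embeds in some $G_n$. We deduce that the limit has no second homology, and then that nothing lies beyond it.

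The rank is a dimension over the division ring of an orderable group. The corresponding notions of $L^2$-independence and $L^2$-closure are due to Antol\'{\i}n and Jaikin-Zapirain~\cite{AJ22,JZ24}; see also~\cite{JKS26}, and~\cite{dSHHS19} for related ideas in von Neumann algebras. The homological facts we need about them follow from a \emph{Tree Theorem}, which is proved in Section~\ref{sec:tree}. Its starting point is in the spirit of the almost invariant sets of Dicks and Dunwoody~\cite{DD89} and of Bergman's use of orders on supports of derivations~\cite{Ber99}. We do not treat $R=\Z/p$.

\section{Localization, independence, and hypercentral modules}

\subsection{$HR$-localization of groups}
A homomorphism is \emph{$2$-connected over $R$} if it is bijective on $H_1(-;R)$ and onto on $H_2(-;R)$. A group $L$ is \emph{$HR$-local} if $\operatorname{Hom}(-,L)$ turns these homomorphisms into bijections.

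We use the following facts from~\cite{Bou77}. The map $G\to E^R(G)$ is characterized by being $2$-connected with local target. The kernel of a homomorphism between local groups is local. If $R\subset R'$, then $HR'$-local groups are $HR$-local. For $F$ free of finite rank, $E^R(F)/\gamma^R_\omega$ is the $R$-nilpotent completion $\widehat F_R$.

Here $\gamma^R_1(G)=G$, the group $\gamma^R_{\alpha+1}$ is the kernel of $\gamma^R_\alpha\to(\gamma^R_\alpha/[G,\gamma^R_\alpha])\otimes R$, and one intersects at limit ordinals. We write $\gamma_\alpha=\gamma^\Z_\alpha$. Thus $\gamma_\alpha\subset\gamma_\alpha^R\subset\gamma_\alpha^\Q$.

\subsection{Independence}
Let $G$ be a bi-ordered group. For a field $k$, the series over $G$ with well-ordered support form the Malcev--Neumann division ring $k((G))$. Put $\cD=\Q((G))$, and let $D_G\subset\cD$ be the division ring generated by $\Q G$. By Hughes' theorem~\cite{Hug70}, the $\Q G$-ring $D_G$ does not depend on the order. In particular $g\mapsto g^{-1}$ extends to $D_G$, and we use it to pass between left and right modules.

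For a $G$-set $X$, let $\Delta(X)$ be the kernel of the augmentation $\Z[X]\to\Z$. Recall that $H_{n+1}(G,K;M)=\Tor_n^{\Z G}(M,\Delta(G/K))$, and similarly in cohomology. Put
\[
\Omega(G)=D_G\otimes_{\Z G}\Delta(G),\qquad dg=1\otimes(g-1).
\]

\begin{defi}
Elements $g_1,\dots,g_r$ are \emph{independent} in $G$ if the $dg_i$ are linearly independent in $\Omega(G)$. The \emph{closure} of $S\subset G$ is the subgroup of those $g$ for which $dg$ lies in the span of $dS$. A subgroup $K$ is \emph{closed} if it is its own closure. It is \emph{independent} if $D_G\otimes_{D_K}\Omega(K)\to\Omega(G)$ is injective, or equivalently if $H_1(K;D_G)\to H_1(G;D_G)$ is injective. A $\Q G$-module is \emph{$D$-torsion-free} if it embeds in a $D_G$-vector space.
\end{defi}

\begin{defi}
A group is \emph{$2$-independent} if its finitely generated subgroups are residually torsion-free nilpotent, so that it is bi-orderable, and any two elements which generate a non-cyclic subgroup are independent.
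\end{defi}

Tensor products commute with directed limits. Hence independence of elements, $D$-torsion-freeness and $2$-independence pass to subgroups, and can be tested on finitely generated subgroups.

\subsection{Hypercentral modules and prounipotent groups}
A $\Q G$-module $C$ is \emph{hypercentral of length at most $\lambda$} if it has a continuous ascending series of length $\lambda$ with trivial action on the factors. Its linear dual $C^*$ then has a descending series of the same kind. If $C$ and $C'$ have length at most $\omega^n$, so does $C\otimes C'$: filter by natural sums of ordinals. Over a finitely generated subgroup, $C$ is a union of finite-dimensional unipotent modules. Induction along the series shows that, for a hypercentral $\Gamma$-module $C$,
\begin{equation}\label{eq:lift}
H_2(\Gamma;\Q)=0\quad\Longrightarrow\quad H^2(\Gamma;C^*)=H_2(\Gamma;C)^*=0.
\end{equation}
The same holds for the relative homology of a homomorphism to $\Gamma$.

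Prounipotent groups are over $\Q$ and are identified with their rational points. For such a group $\bU$ we write $\cO(\bU)$ for the coordinate ring, $\Lambda(\bU)=\cO(\bU)^*$ for the completed group algebra, and $\gamma_m\bU$ for the closed lower central series. The prounipotent completion of a group $H$ is $\widehat H$. A rational $\bU$-module is \emph{cofree} if it is a direct sum of copies of $\cO(\bU)$. A rational module whose first rational cohomology vanishes is cofree, and so is the tensor product of a rational module with a cofree one; see~\cite{LM82}.

If $M=B^*$ is a dual vector space, put $M^{\hot m}=(B^{\otimes m})^*$. The free prounipotent group $\bN(M)$ on $M$ has coordinate ring $\bigoplus_mB^{\otimes m}$ and completed group algebra $\prod_mM^{\hot m}$. Its factor $\gamma_m/\gamma_{m+1}$ is a natural direct summand of $M^{\hot m}$.

\section{Two lemmas: ranks and walls}

The first lemma is essentially due to Eizenbud and Lichtman~\cite{EL87}.

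\begin{lemma}\label{lem:rank}
Let $\bU$ be prounipotent. There is a division ring $\cE(\bU)\supset\Lambda(\bU)$ over which the rank of a matrix with entries in $\Lambda(\bU)$ is the maximum of its ranks over the Ore domains $\Lambda(\bU')$, where $\bU'$ runs through the finite-dimensional quotients of $\bU$. For every subgroup $S\le\bU$, the division subring generated by $\Q S$ is $D_S$.
\end{lemma}

\begin{proof}
Each $\Lambda(\bU')$ is a Noetherian domain. Dividing $\bU'$ by a central line divides this ring by a central element $t$ with $\bigcap_j(t^j)=0$. Rows which are independent modulo $t$ are independent, so the rank increases with $\bU'$. Take for $\cE(\bU)$ the ultraproduct of the division rings of fractions, along an ultrafilter containing the tails of the directed set of quotients.

Division rings generated by $\Q S$ are determined by the ranks of matrices over $\Q S$~\cite{Coh95}, so we may assume that $S$ is countable. Given a matrix, choose a tower of quotients $\bU'$ on which its rank is maximal, and whose kernels $N_n$ in $S$ intersect trivially. Order $S$ so that all $N_n$ are convex. Consider the series whose support, for some $n$, meets each coset of $N_n$ in a finite set. They form a division ring, because for large $n$ the least coset meets the support in one element. This division ring contains $D_S$ and maps to the ultraproduct of the $\Q((S/N_n))$. So the two ranks agree.
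\end{proof}

Now let $G$ be bi-ordered and let $X$ be a $G$-set with a base point $x_0$. Put
\[
V=\cD\otimes_{\Z G}\Delta(X),\qquad \langle x,y\rangle=1\otimes(y-x).
\]
The map $x\mapsto\langle x_0,x\rangle$ is equivariant for the affine action $v\mapsto gv+\langle x_0,gx_0\rangle$ on $V$.

Choose a basis $\langle x_i,y_i\rangle$, $i\in I$, of $V$. The elements of the free $G$-set $W=G\times I$ are called \emph{walls}. We order $W$ lexicographically, first by $G$. We identify $w=(g,i)$ with the vector $\langle w^-,w^+\rangle$, where $w^-=gx_i$ and $w^+=gy_i$ are its \emph{ends}. Then $V$ consists of the series $\sum a_ww$ whose support is well-ordered and meets finitely many orbits. Let $f_w(x)$ be the coefficient of $w$ in $\langle w^-,x\rangle$, so that
\[
\langle x,y\rangle=\sum_w\,(f_w(y)-f_w(x))\,w.
\]

\begin{lemma}\label{lem:walls}
Each $f_w$ takes exactly the values $0$ and $1$, and so cuts $X$ into two sides. Distinct walls are nested: some side of one is disjoint from some side of the other.
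\end{lemma}

\begin{proof}
Let $f$ be a polynomial in the $f_w$. For $x,y\in X$, the set of $g$ with $f(g^{-1}x)\ne f(g^{-1}y)$ is well-ordered, since this holds for each $f_w$. Hence
\[
\langle x,y\rangle\longmapsto\sum_g\,(f(g^{-1}y)-f(g^{-1}x))\,g
\]
defines a $\cD$-linear form on $V$. If $f$ has equal values at the two ends of every wall, this form vanishes on the basis, and so $f$ is constant.

Now $f_w$ separates the ends of $w$ and of no other wall. Applying the above to $f_w^2-f_w$ gives the first claim. For $w\ne w'$, let $A$ be the side of $w$ which misses the ends of $w'$, and $A'$ the side of $w'$ which misses the ends of $w$. Applying it to $1_A1_{A'}$ gives $A\cap A'=\emptyset$.
\end{proof}

\section{The Tree Theorem}\label{sec:tree}

We keep the notation of Lemma~\ref{lem:walls}.

\begin{TT}\label{thm:tree}
There is a subset $T\subset V$, invariant under the affine action and containing the image of $X$, such that for every field $k$
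\begin{enumerate}
\item $\Tor_1^{\Z G}(k((G)),\Delta(T))=0$;
\item $\Tor_n^{\Z G}(M,\Delta(T))=0$ for all $kG$-modules $M$ and all $n\ge2$.
\end{enumerate}
\end{TT}

The set $T$ is a tree, in general not a simplicial one. We cut each interval at its least wall and repeat this transfinitely. The depth of the cutting filters the relations of $\Delta(T)$, and the factors of the filtration are signed permutation modules.

\subsection{Segments and pieces}
Let $T$ consist of the vectors $\sum_w(p(w)-f_w(x_0))w\in V$ such that $p\colon W\to\{0,1\}$ agrees, on any two walls, with $w\mapsto f_w(x)$ for some $x\in X$. So a point of $T$ chooses a side of each wall.

Nestedness has the usual consequences. The walls separating two points $x,y\in T$ are linearly ordered by inclusion of the sides chosen by $x$. We say that they \emph{cross} $(x,y)$, and we call this their order from left to right. The words ``least'' and ``increasing'' always refer to the order of $W$. Changing $x$ on a left initial part of these walls gives a point of $T$, and these points form the interval $[x,y]$. The two points next to a wall $w$ are the ends of $w$. Two intervals which meet do so in an interval, and any three points have a median.

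A \emph{segment} is a pair $s=(x,y)$ of distinct points, viewed as an oriented interval. Its \emph{top} is the least wall crossing it. Let $\cC$ be the $k$-space spanned by the segments, with $(y,x)=-(x,y)$ and $(x,x)=0$. It is a free $kG$-module, since $G$ acts freely on tops. Define $\cZ$ by the exact sequence
\[
0\to\cZ\to\cC\to k\otimes\Delta(T)\to0.
\]
Since medians exist, $\cZ$ is spanned by the elements $(x,y)-(x,p)-(p,y)$ with $p\in[x,y]$.

If $w$ crosses $s$, let $s(w)$ be the largest subsegment of $s$ with top $w$. These are the \emph{pieces} of $s$. Two pieces are nested or have no wall in common. A piece of $s$ lying in a subsegment $s'$ is a piece of $s'$, and a piece of a piece of $s$ is a piece of $s$.

A \emph{branch} of $s$ is a non-empty set of pairwise nested pieces which contains, with any piece, all larger ones. Its terms are well-ordered by reverse inclusion, since their tops increase. At a limit position, the term is the intersection of the earlier terms. The \emph{limit} of a branch is the intersection of all its terms; it may be a single point. Any run of consecutive terms is again a branch.

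A \emph{germ of degree $\alpha$} is a class of branches of length $\omega^\alpha$, two being equivalent if they share a tail. Germs of degree $0$ are segments. The terms common to two branches are consecutive in each. So distinct germs of the same degree have disjoint representatives.

For a branch $\beta$, let $[\beta]$ be the function on segments which is $1$ on its terms, $-1$ on their reverses, and $0$ elsewhere. Define $\Phi(s)$ in the same way from the set of all pieces of $s$, and extend $\Phi$ linearly to $\cC$. Looking at the least top in a linear combination shows that $\Phi$ is injective. Each of these functions $f$ is eventually constant along any germ $\xi$, and we write $f(\xi)$ for the eventual value. We say that $\xi$ \emph{occurs} in $\beta$ if $[\beta](\xi)\ne0$.

Let $\cS$ be the span of all $[\beta]$, and $\cS_{\le\alpha}$ the span of those of length less than $\omega^{\alpha+1}$. Put $\cS_{<\alpha}=\sum_{\delta<\alpha}\cS_{\le\delta}$. In a branch of length less than $\omega^{\alpha+1}$ there occur finitely many germs of degree $\alpha$ and none of higher degree. By Cantor's normal form, evaluation on germs identifies $\cS_{\le\alpha}/\cS_{<\alpha}$ with the space $\cG_\alpha$ spanned by the germs of degree $\alpha$, where reversal acts as $-1$.

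\subsection{The filtration of the relations}
Let $s=(x,y)$ and consider either of two situations:
\begin{itemize}
\item $p=q$ is an interior point of $s$, and $\beta$ consists of the pieces having $p$ in their interior;
\item $\beta$ is a branch of $s$ whose length is a limit ordinal, and $[p,q]$ is its limit.
\end{itemize}
In both, no top of $\beta$ crosses $[p,q]$, and each piece outside $\beta$ lies in $[x,p]$, $[p,q]$ or $[q,y]$. Let $\beta^-$ consist of the segments $t\cap[x,p]$, for those $t\in\beta$ whose top crosses $[x,p]$. Define $\beta^+$ likewise from $[q,y]$. These are branches or are empty. Comparing pieces wall by wall gives
\begin{equation}\label{eq:phi}
\Phi\big((x,y)-(x,p)-(p,q)-(q,y)\big)=[\beta]-[\beta^-]-[\beta^+].
\end{equation}
The first situation shows that $\Phi(\cZ)\subset\cS$. Let $\cZ_{\le\alpha}$ and $\cZ_{<\alpha}$ be the preimages in $\cZ$ of $\cS_{\le\alpha}$ and $\cS_{<\alpha}$, and put
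\[
\gr_\alpha=\cZ_{\le\alpha}/\cZ_{<\alpha}\subset\cG_\alpha.
\]

Suppose that $\beta$ has length $\omega^\alpha$ with $\alpha\ge1$, and germ $\xi$. Write $\rho(\beta)\in\cZ_{\le\alpha}$ for the cycle in~\eqref{eq:phi}. The ordinal $\omega^\alpha$ is not a union of two subsets of smaller order type, so at least one of $\beta^-,\beta^+$ has length $\omega^\alpha$. The germs of those which do are the \emph{left} and \emph{right halves} of $\xi$. Let $\partial\xi$ be the sum of the halves.

Call a germ \emph{terminal} if its limit is a single point which is eventually an endpoint of its terms. Halves are terminal, and $\partial\xi=\xi$ for terminal $\xi$. In degree $0$, call a segment terminal if only one wall crosses it. For $s=(x,y)$, let $\partial s=(p,q)$ be the terminal subsegment crossed by its top, and let $\rho(s)=s-(x,p)-(p,q)-(q,y)$.

In every degree $\partial$ projects $\cG_\alpha$ onto the span of the terminal germs, and $\rho(\beta)$ has class $\xi-\partial\xi$.

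\begin{lemma}\label{lem:gr}
We have $\gr_\alpha=\ker\partial$. So $\gr_\alpha$ has the basis $\xi-\partial\xi$, where $\xi$ runs through the non-terminal germs of degree $\alpha$ up to reversal.
\end{lemma}

\begin{proof}
We must show that $\partial$ kills the class of each $z\in\cZ_{\le\alpha}$. Since $z$ is a cycle, the signed number of times that a given wall crosses $z$ is zero. For $\alpha=0$ this is the claim.

Let $\alpha\ge1$, and let $\eta$ be a terminal germ of degree $\alpha$ with terms $(x_\mu,p)$ and tops $w_\mu$. Let $\Xi$ be the set of germs, of any degree, for which the tops of $\beta^-$ are cofinal among those of $\beta$, and $\beta^-$ ends in $\eta$. They all have degree at least $\alpha$. Those of degree $\alpha$ are the germs with left half $\eta$.

If a segment $s$ contains some $(x_\mu,p)$, with its orientation, then exactly one germ in $\Xi$ consists of pieces of $s$. It is the one in which the $s(w_\mu)$ are cofinal. Otherwise there is none. Hence $\sum_{\xi\in\Xi}\Phi(s)(\xi)$ is, for large $\mu$, the signed number of times that $w_\mu$ crosses $s$. So $\sum_{\xi\in\Xi}\Phi(z)(\xi)=0$. Germs of degree above $\alpha$ do not contribute, and what remains is the coefficient of $\eta$ in $\partial$ of the class of $z$.
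\end{proof}

A germ is \emph{periodic} if some $g\ne1$ preserves it up to reversal. A germ has \emph{finite type} if its degree is a successor $\delta+1$ and the germs of degree $\delta$ occurring in a representative lie in finitely many orbits. In that case the terms at the positions $\omega^\delta n$, $n\ge1$, also lie in finitely many orbits.

\begin{lemma}\label{lem:germs}
\begin{enumerate}
\item The limit of a germ of finite type is a point.
\item A periodic germ has finite type and infinite cyclic stabilizer.
\item If two distinct germs of finite type have the same left half, then one of them is periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Infinitely many terms have the form $g_jt$ with $t$ fixed. The $g_j$ increase, since the tops do. If a wall $w$ crossed the limit, the walls $g_j^{-1}w$ would cross $t$ and decrease, which is impossible.

(2) An element $g$ of the stabilizer induces an order isomorphism between two tails of $\omega^\alpha$. If it fixes a position it fixes a wall, so $g=1$. This always happens unless $\alpha=\delta+1$. In that case $g$ shifts the positions $\omega^\delta n$ for large $n$, and the shift embeds the stabilizer in $\Z$.

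(3) Let $\xi\ne\xi'$ have degree $\delta+1$ and left half $\eta$. By (1), both have the same limit point $p$ as $\eta$. For $\delta=0$, each late top of $\eta$ is the top of a term of $\xi$ and of a term of $\xi'$, and these two terms start at the same point. For $\delta>0$, the tops of a late germ of degree $\delta$ in $\eta$ are cofinal in a germ of degree $\delta$ in $\xi$ and in one in $\xi'$. The limits of these two germs are terms which start at the same point. Passing to a subsequence, we get infinite sequences of terms $g_jt$ of $\xi$ and $g'_jt'$ of $\xi'$, with $t,t'$ fixed and with common initial points $x_j$.

The segments $g_jt$ and $g'_jt'$ meet exactly in $[x_j,p]$. Otherwise both germs would eventually consist of pieces of the intersection. They would share the pieces whose tops are those of $\eta$, and so be equal.

After translating $t'$ we may assume $g_1=g_1'$. Then $t$ and $t'$ leave their initial point $x$ in the same direction, and each $h_j=g_j^{-1}g_j'$ fixes $x$ and this direction. If $t$ has a leftmost wall, all $h_j$ are trivial. Otherwise the pieces of $t$ which start at $x$ end in a terminal germ, and the $h_j$ preserve it. By (2), either all $h_j$ are trivial, or $h_j=a^{n_j}$, where $a$ maps some initial piece $u\subset t\cap t'$ to a smaller piece.

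The intervals $t\cap h_jt'$ and $h_j^{-1}t\cap t'$ end at $g_j^{-1}p$ and $g_j'^{-1}p$. We claim that one of these points is the same for two values of $j$. This is clear if $h_j$ repeats. Otherwise, by symmetry, assume $n_j\to-\infty$ along a subsequence. As $n\to-\infty$ the segments $a^nu$ grow and their tops decrease, so they do not all lie in $t$. Once $a^nu\not\subset t$, the interval $t\cap a^nt'=t\cap a^nu$ no longer changes. This proves the claim.

Say $g_j^{-1}p=g_l^{-1}p$ with $j\ne l$. Then $g_lg_j^{-1}$ fixes $p$ and sends one term of $\xi$ to another. From any term on, $\xi$ consists of all pieces of that term which contain a segment ending at $p$ from the left. So $g_lg_j^{-1}$ preserves $\xi$.
\end{proof}

\subsection{Series of relations}
Write $\cD_k=k((G))$. In this subsection tensor products are over $kG$. Periodic germs vanish in $\cD_k\otimes\cG_\alpha$, because $1\pm g$ is invertible for $g\ne1$. So an element of this space is a series of non-periodic germs, with a well-ordered part in each of finitely many orbits. We speak of its \emph{support}. For a germ $\xi$, let $W(\xi)$ be the initial segment of $W$ generated by its tops.

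Call a germ $\theta$ \emph{inner} if some wall $w$ crosses its limit. This includes all segments. If $h\theta$ occurs in $\beta$, then $hw$ crosses the first term of $\beta$, so these $h$ form a well-ordered set. Therefore the sum
\[
m_\theta\Big(\sum_g a_gg\otimes f\Big)=\sum_g a_g\,f(g^{-1}\theta)
\]
is finite, and defines a function on $\cD_k\otimes\cS$. Through $\Phi$ it is defined on $\cD_k\otimes\cZ_{\le\alpha}$. When $\theta$ is a segment, the same formula defines it on $\cD_k\otimes\cC$.

\begin{lemma}\label{lem:series}
Let $z\in\cD_k\otimes\cZ_{\le\alpha}$ have image $\bar z\in\cD_k\otimes\cG_\alpha$. Let $W'$ be an initial segment of $W$, and suppose that $m_u(z)=0$ for all segments $u$ with top in $W'$. Then
\begin{enumerate}
\item no germ $\xi$ in the support of $\bar z$ has $W(\xi)\subset W'$;
\item $m_\theta(z)=0$ for every inner germ $\theta$ with $W(\theta)\subset W'$.
\end{enumerate}
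\end{lemma}

\begin{proof}
We use induction on $\alpha$. The case $\alpha=0$ is the hypothesis. For $\alpha\ge1$, Lemma~\ref{lem:gr} gives
\begin{equation}\label{eq:trunc}
z=\sum_ia_i\otimes\rho(\beta_i)+z',
\end{equation}
where the sum is finite, the germs of the $\beta_i$ lie in the support of $\bar z$, each $a_i$ has least group element $1$, and $z'$ comes from a lower degree. We may replace the $\beta_i$ by tails, at the cost of changing $z'$.

Suppose that an initial segment $W''\subset W'$ contains no $W(\xi)$ with $\xi$ in the support. Choose tails whose tops lie outside $W''$. The first sum in~\eqref{eq:trunc} then contributes nothing to $m_\theta$ when $W(\theta)\subset W''$. Induction, applied to $z'$, gives (2) for $W''$. In particular (1) implies (2).

Assume that (1) fails. Choose $\xi$ in the support with $W(\xi)$ least. By the last paragraph,
\begin{equation}\label{eq:vanish}
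m_\theta(z)=0\quad\text{for every inner $\theta$ with } W(\theta)\subsetneq W(\xi).
\end{equation}

We may assume that $\xi$ does not have finite type. Indeed, suppose it does, and reverse it if necessary so that it has a left half $\eta$. If $g\ne1$ fixed $\eta$, then $\xi$ and $g\xi$ would contradict Lemma~\ref{lem:germs}(3). So $\eta$ is not periodic. As $\partial\bar z=0$, the support contains another germ $\xi'$ with left half $\eta$. We have $W(\xi')=W(\eta)=W(\xi)$, and $\xi'$ does not have finite type, by the same lemma.

Now write $\Phi(z)=\sum_jb_j\otimes[\sigma_j]+y$, with a finite sum and with $y$ coming from $\cS_{<\alpha}$. Here the $\sigma_j$ represent distinct orbits of the support, each $b_j$ has least group element $1$, and the $\sigma_j$ and their reverses are pairwise disjoint. We may take $\xi$ to be the germ of $\sigma_1$.

Some germ $\theta$ of degree less than $\alpha$ occurs in $\sigma_1$ and has no translate occurring in the finitely many branches of $y$. If $\alpha$ is a limit, take $\theta$ of large enough degree. If $\alpha=\delta+1$, take it of degree $\delta$, using that $\xi$ does not have finite type. This germ is inner, since its limit is a term of $\sigma_1$.

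Let $h\le1$ be least such that $h\theta$ occurs in some $\sigma_j$. This $j$ is unique, and for $g>1$ the germ $g^{-1}h\theta$ occurs in none of the $\sigma_l$. So $m_{h\theta}(z)$ is, up to sign, the leading coefficient of $b_j$. This contradicts~\eqref{eq:vanish}.
\end{proof}

\subsection{Proof of the Tree Theorem}
Put $Q_\alpha=\cC/\cZ_{<\alpha}$. For large $\alpha$ this is $k\otimes\Delta(T)$. If an element of $\cD_k\otimes_{kG}\cZ_{\le\delta}$ vanishes in $\cD_k\otimes_{kG}\cC$, then it comes from a lower degree, by Lemma~\ref{lem:series}(1) with $W'=W$ and because $\gr_\delta$ is a summand of $\cG_\delta$. By induction it is zero. Hence
\begin{equation}\label{eq:tor1}
\Tor_1^{kG}(\cD_k,Q_\alpha)=0\quad\text{for all }\alpha,
\end{equation}
which proves (1).

Let $M$ be a right $kG$-module. We claim that $M\otimes\Delta(T)$, with the diagonal action, embeds in a $\cD_k$-vector space. Since $T\subset V$, the difference of two distinct points is non-zero in $D_G\otimes_{\Z G}\Delta(T)$. The ring $D_G$ does not depend on the order. So Lemma~\ref{lem:walls}, applied to the $G$-set $T$ and the \emph{opposite} order, gives nested walls $f'_{(g,i)}$ which separate the points of $T$. Consider the map
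\[
m\otimes(y-x)\longmapsto\Big(\sum_g\big(f'_{(g,i)}(y)-f'_{(g,i)}(x)\big)\,(mg)\,g^{-1}\Big)_i\in\bigoplus_iM((G)).
\]
It is equivariant when $G$ acts on series by right multiplication. Given a finite set of at least two points, a side whose intersection with the set is minimal non-empty contains just one of them, by nestedness. So the map is injective, as claimed.

We show by induction that $Q_\alpha$ has flat dimension at most one. The module $Q_0=\cC$ is free, and limit stages are directed limits. At a successor stage we must show that
\[
\Tor_1(M,\gr_\alpha)\to\Tor_1(M,Q_\alpha)
\]
is injective. For $p\in T$, let $\gr_{\alpha,p}$ be spanned by the basis elements $\xi-\partial\xi$ for which $\xi$ has limit $\{p\}$. By Lemma~\ref{lem:germs}, $\gr_\alpha$ is the direct sum of a free module and $\bigoplus_p\gr_{\alpha,p}$. Factor the inclusion of the latter as
\[
\bigoplus_p\gr_{\alpha,p}\longrightarrow k[T]\otimes_k Q_\alpha\longrightarrow Q_\alpha,
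\]
where the first map sends $z\in\gr_{\alpha,p}$ to $p\otimes z$.

The first map is split injective. A retraction sends $p\otimes s$ to $\sum\Phi(s)(\xi)\,(\xi-\partial\xi)$, summed over the basis of $\gr_{\alpha,p}$. At most one term is non-zero, the one whose germ ends the branch of pieces of $s$ having $p$ in their interior.

The second map is injective on $\Tor_1(M,-)$ if $\Tor_1(M\otimes\Delta(T),Q_\alpha)=0$. Since $Q_\alpha$ has flat dimension at most one, $\Tor_1(-,Q_\alpha)$ is left exact. So this group vanishes by the claim and~\eqref{eq:tor1}. This proves (2). \qed

\section{Applications to group homology}

In this section $M$ denotes any module over the group algebra of $G$ over a field.

\begin{cor}\label{cor:closed}
A closed subgroup $K$ of a bi-orderable group $G$ is independent, and $H_2(K;M)\to H_2(G;M)$ is injective.
\end{cor}

\begin{proof}
Take $X=G/K$. As $K$ is closed, it is the stabilizer of $0\in T$. So $\Z[G/K]$ is a summand of $\Z[T]$. Apply the Tree Theorem to the long exact sequence of $\Delta(T)\to\Z[T]\to\Z$.
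\end{proof}

Fix an order on $G$ and a basis $dg_i$, $i\in I$, of $\Omega(G)$. This gives walls on $X=G$. For $K\le G$, put $W_K=\{(g,i)\mid g,g_i\in K\}$. Call $K$ \emph{convex} if every wall separating two elements of $K$ lies in $W_K$. Intersections of convex subgroups are convex. If $\Omega(K)$ is spanned by the $dg_i$ with $g_i\in K$, then $K$ is convex. So each independent subgroup is convex for some basis.

The projection argument in (2) below is like the one used for hyperbolically embedded subgroups in~\cite{FPS15}.

\begin{prop}\label{prop:dim}
Let $G$ be $2$-independent.
\begin{enumerate}
\item We have $H_3(G;M)=0$ and $H_2(G;D_G)=0$. In particular $H_2(G;\Z)$ is torsion-free.
\item If $K$ is convex, then $H_2(K;M)\to H_2(G;M)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Take $X=G$. If $g$ fixes $v\in V$, then $dg=(1-g)v$. So the stabilizers of points of $V$ are locally cyclic, and have homological dimension at most one. Now (1) follows from the Tree Theorem.

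For (2), let $\pi(g)\in V$ be the part of the series $dg$ supported on $W_K$. The map $\pi$ from $G$ onto its image $Y$ is $K$-equivariant. It is injective on $K$, so we regard $K$ as a subset of $Y$.

We claim that for $x,y,z\in G$ there is at most one coset $gK$ such that $\pi g^{-1}$ is injective on the triple. Each wall which separates two of the points cuts off one of them from the others; this divides these walls into three legs. If the three images are distinct, then $gW_K$ meets at least two legs. Suppose this holds for two cosets. Then some leg contains a wall of each. Name the cosets so that $w\in gW_K$ is farther from the median than $w'\in g'W_K$, and choose $w''\in gW_K$ in another leg. Then $w'$ separates the ends of $w$ from those of $w''$. These ends lie in $gK$, so $w'\in gW_K$ and $gK=g'K$.

For a set $S$, let $C_*(S)$ be the oriented chain complex of the full simplex on $S$. Its module of $1$-cycles is $Z(S)=C_2(S)/\partial C_3(S)$. By the claim, $\sigma\mapsto\sum_{gK}g\otimes\pi(g^{-1}\sigma)$ is defined on $2$- and $3$-chains. It gives a map $Z(G)\to\Z G\otimes_{\Z K}Z(Y)$ which restricts to the inclusion $Z(K)\subset Z(Y)$.

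The $1$-chains on $K$, $G$ and $Y$ are free modules, since an element which preserves a pair fixes the least wall separating it. So in each case $\Tor_1(M,\Delta)$ embeds in the tensor product of $M$ with $Z$. Hence a class in $H_2(K;M)=\Tor_1^{\Z K}(M,\Delta(K))$ which dies in $G$ also dies in $\Tor_1^{\Z K}(M,\Delta(Y))$. It then comes from $\Tor_2^{\Z K}(M,\Z[Y\setminus K])$, which is zero because the stabilizers are locally cyclic.
\end{proof}

\begin{lemma}\label{lem:rel}
Let $H$ be $2$-independent with $d$ generators, and let $K\le H$ be independent. Let $Y$ be the kernel of the surjection $(\Q H)^d\to\Q\otimes\Delta(H/K)$ given by the generators. Then $Y$ is flat. There is a finite $m\times d$ matrix $P$ with rows in $Y$ such that, for every hypercentral module $C$ whose dual $L$ is $D$-torsion-free,
\begin{enumerate}
\item $L\otimes_{\Q H}Y\to L^d$ is injective with image $L^mP$;
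\item $H^2(H,K;C)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:dim}, $H_3(H,K;-)$ vanishes on $\Q H$-modules and $H_2(H,K;D_H)=0$. So $Y$ is flat, and $L\otimes Y\to L^d$ is injective for every $D$-torsion-free $L$.

Let $\mathfrak a$ be the augmentation ideal of $\Q H$. In a free module, elements which are independent modulo $\mathfrak a$ are independent over $D_H$, by Lemma~\ref{lem:rank}. By Lazard's theorem $Y$ is a directed limit of free modules, so the same holds in $Y$. Thus $\dim Y/\mathfrak aY\le d$. Let the rows $y_1,\dots,y_m$ of $P$ span $Y$ modulo $\mathfrak aY$. They generate $Y$ modulo each $\mathfrak a^jY$, and each element of $C$ is killed by some $\mathfrak a^j$. So the image of $L\otimes Y$ annihilates the kernel of $P\colon C^d\to C^m$. The annihilator of this kernel is $L^mP$, which gives (1).

For (2), we must extend a homomorphism $f\colon Y\to C$ to $(\Q H)^d$. It is determined by the linear form $l\otimes y\mapsto l(f(y))$ on $L\otimes Y$. By (1), it is therefore determined by the vector $(f(y_i))\in C^m$, and this vector annihilates the kernel of $L^m\to L^d$. So the vector equals $Pc$ for some $c\in C^d$, and $c$ defines the extension.
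\end{proof}

Take $K=1$ and $L=\Lambda=\Lambda(\widehat H)$, which is $D$-torsion-free by Lemma~\ref{lem:rank}. Then $\Lambda\otimes Y=\Lambda^mP$ is closed in $\Lambda^d$. It is also finitely generated and flat over the local ring $\Lambda$. Writing $J$ for the augmentation ideal of $\Lambda$, we conclude that
\begin{equation}\label{eq:J}
J=\Lambda^d/\Lambda^mP,\qquad\text{and}\qquad\Lambda\otimes_{\Q H}Y\text{ is free of finite rank.}
\end{equation}

Call a subgroup of $G$ \emph{admissible} if it is independent and lies in a finitely generated subgroup.

\begin{cor}\label{cor:adm}
Let $G$ be countable and $2$-independent. Every finite subset lies in an admissible subgroup. If $C$ is hypercentral with $D$-torsion-free dual, then $H^2(G,K;C)=0$ for all admissible $K$. In particular $H^2(G;C)=0$.
\end{cor}

\begin{proof}
Given a finite set $S$, choose a finitely generated $H\supset S$ such that $dS$ has the same rank in $\Omega(H)$ as in $\Omega(G)$. The closure of $S$ in $H$ is admissible, by Corollary~\ref{cor:closed}.

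So $G$ is the union of a chain $K=K_0\le H_1\le K_1\le H_2\le\cdots$ with $K_i$ admissible and $H_i$ finitely generated. Consider an extension of $G$ by $C$. By Lemma~\ref{lem:rel}(2), a splitting over $K_i$ extends to $H_{i+2}$, and so to $K_{i+1}$. Hence every splitting over $K$ extends to $G$.
\end{proof}

\section{A tower of quotients}

Say that $(G,C)$ has \emph{level $n$} if $G$ is a countable $2$-independent group and $C$ is a non-zero hypercentral $\Q G$-module, of length at most $\omega^n$, whose dual is $D$-torsion-free. We fix a non-zero invariant vector, and so regard $\Q$ as a submodule of $C$.

\begin{lemma}\label{lem:cofree}
If $(G,C)$ has level $n$, then $C$ lies in a hypercentral module $\widetilde C$ of length at most $\omega^{n+1}$ which is cofree over $\widehat K$ for every admissible $K$.
\end{lemma}

\begin{proof}
We construct $C=C_0\subset C_1\subset\cdots$ such that each factor is a direct sum of copies of $C$. Such sums have $D$-torsion-free duals. By Corollary~\ref{cor:adm} and induction, $H^2(G,K;C_j)=0$ for admissible $K$, and $H^2(G;C_j)=0$. By Eklof's lemma~\cite{Ekl77}, the vanishing of $\Ext^2(-,C_j)$ passes to transfinite extensions. So it holds for all hypercentral modules.

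Regard $U=H^1(G;C_j)$ as a trivial module. Since $(U\otimes C)/U$ is hypercentral, the universal class in $\Ext^1(U,C_j)$ extends to $\Ext^1(U\otimes C,C_j)$. Let $C_{j+1}$ be the resulting extension. Then $H^1(G;C_j)\to H^1(G;C_{j+1})$ is zero.

Put $\widetilde C=\bigcup_jC_j$. It is a rational $\widehat K$-module, because $K$ lies in a finitely generated subgroup. A rational $1$-cocycle takes values in some $C_j$. Its restriction to $K$ extends to $G$, and so becomes a coboundary in $C_{j+1}$. Hence $H^1(\widehat K;\widetilde C)=0$.
\end{proof}

\begin{prop}\label{prop:step}
Let $\Gamma$ be a countable group with $H_2(\Gamma;\Q)=0$. Let $G=\Gamma/N$, and let $(G,C)$ have level $n$. There are a quotient $G^+=\Gamma/N^+$ with $N^+\subset N$ and a $G^+$-module $C^+\supset C$ with the following properties.
\begin{enumerate}
\item $(G^+,C^+)$ has level $n+2$.
\item $N/N^+$ has a descending series of length at most $\omega^{n+2}$ whose factors are torsion-free and centralized by $G^+$.
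\item $N^+$ has trivial image in $(N/[\Gamma,N])\otimes\Q$.
\item Let $s_1,\dots,s_r\in G^+$, with $r\ge0$, have independent images in $G$. Then they are independent in $G^+$, and so are $s_1,\dots,s_r,\nu$ for every $\nu\ne1$ in $N/N^+$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The construction.} Let $\chi\colon N/[\Gamma,N]\to\Q\subset C$ be a homomorphism. Since $H^2(G;C)=0$, it extends to a cocycle $b\colon\Gamma\to C$. Let $\Gamma$ act on $C_\chi=C\oplus\Q e$ with $ge=e+b(g)$. Then $C_\chi/\Q$ is a hypercentral $G$-module of length at most $\omega^n+1$. Choose a linear form $f$ on $C_\chi$ with $f(1)=1$. The cocycle $g\mapsto gf-f$ takes values in $(C_\chi/\Q)^*$, and its value at $\nu\in N$ sends $e$ to $-\chi(\nu)$. Put
\[
C'=\bigoplus_\chi C_\chi/\Q,\qquad B=C'\otimes\widetilde C,\qquad M=B^*,\qquad \bN=\bN(M).
\]
All tensor powers of $B$ are hypercentral of length at most $\omega^{n+1}$.

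The cocycles above form a cocycle $\Gamma\to C'^*$. By~\eqref{eq:lift} it lifts to $M$. This gives a homomorphism $\Gamma\to(\bN/\gamma_2\bN)\rtimes G$. By~\eqref{eq:lift} again, it lifts in turn to each $(\bN/\gamma_m\bN)\rtimes G$. Let $G^+$ be the image of the resulting homomorphism
\[
\Gamma\longrightarrow\bN\rtimes G.
\]
Property (3) holds by construction. Property (2) holds because $\gamma_m\bN/\gamma_{m+1}\bN\subset(B^{\otimes m})^*$. Put
\[
C^+=\cO(\bN)\otimes\widetilde C=\bigoplus_{m\ge0}B^{\otimes m}\otimes\widetilde C.
\]
Filtering by $m$ shows that $C^+$ is hypercentral of length at most $\omega^{n+2}$.

\emph{Local structure.} The remaining claims can be checked in a finitely generated subgroup $S\le G^+$. Its image in $G$ lies in an admissible $K$, which lies in some $H=\langle h_1,\dots,h_d\rangle$. Then $S\le\bN\rtimes\widehat K$, so $S$ is residually torsion-free nilpotent. As $\widetilde C$ is cofree, $(C^+)^*$ is a product of copies of $\Lambda(\bN\rtimes\widehat K)$. It is $D$-torsion-free over $S$ by Lemma~\ref{lem:rank}.

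The group $\widehat K$ acts faithfully on $\widetilde C$, through $\widehat H$. So $\Lambda(\widehat K)\subset\Lambda=\Lambda(\widehat H)$. Since $B$ is cofree, $M\cong\Lambda(\widehat K)^\Theta$ for some set $\Theta$. Put $M'=\Lambda^\Theta$ and $\bN'=\bN(M')$. Then
\[
S\le\bP=\bN'\rtimes\widehat H.
\]
The group $\bP$ is the free prounipotent product of $\widehat H$ and a free group. Its algebra $\Lambda^+=\prod_mM'^{\hot m}\hot\Lambda$ is graded by $m$, and the coordinate vectors $t\in\Theta$ of $M'$ have degree one. The augmentation ideal of $\Lambda^+$ is
\[
(\Lambda^+\otimes_\Lambda J)\ \oplus\ \prod_{t\in\Theta}\Lambda^+t.
\]
So for $s\in S$ we can write
\[
s-1=\sum_ja_j(s)(h_j-1)+\sum_tb_t(s)\,t.
\]
The $b_t(s)$ are unique. By~\eqref{eq:J}, the row $a(s)$ is unique modulo the rows of $P$. Both depend $\Lambda^+$-linearly on $s-1$. Since $D_S\subset\cE(\bP)$, we can prove independence in $S$ by computing ranks over $\cE(\bP)$.

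Let $\nu\in\gamma_m\bN'\setminus\gamma_{m+1}\bN'$. The lowest component of $\nu-1$ is a non-zero element of $M'^{\hot m}$, which does not lie in $M'^{\hot m}\hot J$. Hence $a(\nu)$ can be chosen in degrees at least $m$, while some $b_t(\nu)$ has lowest degree $m-1$.

\emph{Proof of} (4). We may assume $N\ne N^+$. Given $\nu$, choose $t$ as above. Form the matrix with rows $(P,0)$, $(a(s_i),b_t(s_i))$ and $(a(\nu),b_t(\nu))$. The lowest homogeneous components of these rows are
\[
(P,0),\qquad(a(\bar s_i),*),\qquad(0,b)\ \text{ with }b\ne0,
\]
where $\bar s_i\in H$ is the image of $s_i$ and $a(\bar s_i)$ is chosen over $\Q H$. The $\bar s_i$ are independent in $H$, so these components have rank $\operatorname{rk}P+r+1$.

Over a graded domain, rows whose lowest components are independent are themselves independent. The graded finite-dimensional quotients of $\bP$ are cofinal. By Lemma~\ref{lem:rank}, the matrix has rank at least $\operatorname{rk}P+r+1$. This proves (4).

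\emph{Proof that $G^+$ is $2$-independent.} Let $S_0\le S$ be non-cyclic with two generators. It suffices to find two elements of $S_0$ which are independent in $S$. If the image of $S_0$ in $G$ is not cyclic, use (4).

Otherwise, filter $S_0$ by $\bP\supset\bN'\supset\gamma_2\bN'\supset\cdots$. At least two factors are non-trivial. For if not, $S_0$ would be an abelian subgroup of $\bN'$ embedding in one $M'^{\hot m}$. Commuting tensors of the same degree are proportional, so $S_0$ would be cyclic.

Hence $S_0$ contains elements $g\notin\gamma_m\bN'$ and $\nu\in\gamma_m\bN'\setminus\gamma_{m+1}\bN'$ for some $m\ge1$. Choose $t$ as above, and consider the rows $(g-1,b_t(g))$ and $(\nu-1,b_t(\nu))$. The algebra $\Lambda(\bP/\gamma_m\bN')$ agrees with $\Lambda^+$ in degrees less than $m$. In it $\nu-1$ vanishes, while $g-1$ and $b_t(\nu)$ do not. By Lemma~\ref{lem:rank} the two rows have rank two, so $g$ and $\nu$ are independent.
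\end{proof}

\section{The length of the localization tower}

Let $\Gamma$ be a countable group such that $H_2(\Gamma;R)=0$ and $H_1(\Gamma;R)$ is torsion-free. Start from $(G_0,C_0)=(1,\Q)$ and iterate Proposition~\ref{prop:step}. We get pairs $(G_n,C_n)$ of level $2n$, with $G_n=\Gamma/N_n$. By property (2),
\begin{equation}\label{eq:length}
\gamma^\Q_{\omega^{2n}}(G_n)=1.
\end{equation}
Put $G_\infty=\varprojlim G_n$. Below, $k$ is $\Q$ or a field $\Z/p$ with $p$ not invertible in $R$.

\begin{prop}\label{prop:limit}
\begin{enumerate}
\item Each finitely generated subgroup of $G_\infty$ embeds in $G_n$ for large $n$. In particular $G_\infty$ is $2$-independent.
\item $H_2(G_\infty;k)=0$.
\item The kernel of $\Gamma\to G_\infty$ lies in the kernel of $\Gamma\to E^R(\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $S\subset G_\infty$ be finite. By Proposition~\ref{prop:step}(4), the rank of $dS$ in $\Omega(G_n)$ does not decrease with $n$. So it is constant from some $n_0\ge1$ on. Choose $s_1,\dots,s_r\in S$ giving a basis of the span of $dS$ at $n_0$. They give a basis for all $n\ge n_0$.

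For $n\ge n_0$, let $K_n$ be the closure of the image of $S$ in $G_n$. The first assertion of (4) shows that $K_{n+1}$ maps into $K_n$. The second shows that this map is injective. So $K=\varprojlim K_n$, which contains $S$, embeds in each of these $G_n$.

(2) By Proposition~\ref{prop:step}(3) at the first step, $H_1(\Gamma;R)\cong H_1(G_n;R)$ for $n\ge1$. The five-term sequence gives
\[
H_2(G_n;R)\cong(N_n/[\Gamma,N_n])\otimes R.
\]
This module is torsion-free by Proposition~\ref{prop:dim}(1). So Proposition~\ref{prop:step}(3) says that $H_2(G_{n+1};R)\to H_2(G_n;R)$ is zero. As $H_1(G_n;R)$ is torsion-free, the same holds over $k$.

A class in $H_2(G_\infty;k)$ comes from some $K$ as in (1). Regard the $K_n$ as a descending chain of subgroups of $K_{n_0}$ with intersection $K$. By Corollary~\ref{cor:closed}, $ds_1,\dots,ds_r$ is a basis of each $\Omega(K_n)$. So each $K_n$ is convex in $K_{n_0}$ for this basis, and hence so is $K$. By Proposition~\ref{prop:dim}(2) and Corollary~\ref{cor:closed}, the composite
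\[
H_2(K;k)\to H_2(K_{n_0};k)\to H_2(G_{n_0};k)
\]
is injective. It also factors through $H_2(G_{n_0+1};k)$, so it is zero. Thus $H_2(K;k)=0$.

(3) Let $\Gamma'$ be the closure of the image of $\Gamma$ in $G_\infty$. It suffices to show that $\Gamma\to\Gamma'$ is $2$-connected over $R$, since $\Gamma\to E^R(\Gamma)$ then factors through it.

By (2) and Corollary~\ref{cor:closed}, $H_2(\Gamma';k)=0$ for all $k$. Hence $H_1(\Gamma';R)$ is torsion-free. The module $H_2(\Gamma';R)$ is torsion-free of rank zero, so it vanishes. The map $H_1(\Gamma;R)\to H_1(\Gamma';R)$ is split injective, by way of $G_1$. So its cokernel is torsion-free. It remains to show that a homomorphism $\chi\colon\Gamma'\to\Q$ which vanishes on $\Gamma$ is zero.

Let $L$ be the dual of the hypercentral $G_\infty$-module $\bigcup_nC_n$. It embeds in $\prod_{n\ge n_0}C_n^*$ for every $n_0$, so it is $D$-torsion-free by (1). It maps onto $\Q=C_0^*$, and the kernel is the dual of a hypercentral module. We have $H_2(\Gamma',\Gamma;\Q)=0$. By the relative form of~\eqref{eq:lift}, $\chi$ lifts to a cocycle $c\colon\Gamma'\to L$ which vanishes on $\Gamma$.

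By Corollary~\ref{cor:closed}, $\Gamma'$ is independent in $G_\infty$, so $d\Gamma$ spans $\Omega(\Gamma')$. Hence a cocycle from $\Gamma'$ to a $D_{\Gamma'}$-vector space is determined by its values on $\Gamma$. Therefore $c=0$ and $\chi=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $R$ be a subring of $\Q$. Let $G$ be a non-cyclic free group or, more generally, a group such that $H_2(G;R)=0$ and $H_1(G;R)$ is torsion-free of rank at least two. Put $E=E^R(G)$. Then
\begin{enumerate}
\item every finitely generated subgroup of $E$ meets $\gamma^R_{\omega^n}(E)$ trivially for some finite $n$, and so $\gamma^R_{\omega^\omega}(E)=1$;
\item $\gamma^R_{\omega^n}(E)\neq1$ for every finite $n$.
\end{enumerate}
In particular, the $HR$-length of $G$ is exactly $\omega^\omega$.
\end{theorem}

\begin{proof}
We have $H_2(E;R)=0$, and $H_1(E;R)$ is torsion-free. Every countable subset of $E$ lies in a countable subgroup $\Gamma$ whose first and second homology over $R$ inject into those of $E$. To find $\Gamma$, enlarge the subgroup countably many times, each time killing the classes which die in $E$. Since $\Gamma$ lies in a local group, it embeds in $E^R(\Gamma)$. By Proposition~\ref{prop:limit} it embeds in $G_\infty$. In particular $E$ is $2$-independent.

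Suppose that a finitely generated $S\le E$ contains an element $s_n\ne1$ of $\gamma^R_{\omega^n}(E)$ for every $n$. Induction on a countable ordinal $\alpha$ shows that each element of $\gamma^R_\alpha(E)$ lies in $\gamma^R_\alpha$ of a countable subgroup. So we may choose $\Gamma\supset S$ as above with $s_n\in\gamma^R_{\omega^n}(\Gamma)$ for all $n$. By Proposition~\ref{prop:limit}(1), $S$ embeds in some $G_n$. But $s_{2n}$ dies there, by~\eqref{eq:length}. This proves (1).

We turn to (2). Let $F$ be free on $x,y$. We first make an observation. Let $\Pi$ be an $H\Q$-local group with $H_2(\Pi;\Q)=0$, and let $F\to\Pi$ be injective on $H_1(-;\Q)$. Then $E^\Q(F)\to\Pi$ is injective. Indeed, the map extends to a $2$-connected map $F*F'\to\Pi$ with $F'$ free, and $F$ is a retract of $F*F'$.

Let $N$ be the kernel of $E^\Q(F)\to\widehat F_\Q$. We claim that $H_2(N;\Q)=0$. Put $A=\Lambda(\widehat F_\Q)$, with augmentation ideal $\mathfrak m$. By Shapiro's lemma and Proposition~\ref{prop:dim}(1), $H_2(N;\Q)$ embeds in $H_2(E^\Q(F);A)$. A class in the latter comes from an admissible subgroup $K$ of some countable $\Gamma$ as above. By Proposition~\ref{prop:dim}(2), $H_2(K;\Q)=0$, and so $H_2(K;A/\mathfrak m^j)=0$ for all $j$.

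Let $H\supset K$ be a finitely generated subgroup of $\Gamma$, with relation module $Y$ as in~\eqref{eq:J}. The image of the class in $H_2(H;A)\subset A\otimes_{\Q H}Y$ vanishes modulo each $\mathfrak m^j$. By~\eqref{eq:J}, $A\otimes_{\Q H}Y$ is a free $A$-module, so the image is zero. This proves the claim.

Ivanov and Mikhailov showed that $H_2(\widehat F_\Z;\Z)\to H_2(\widehat F_\Q;\Q)$ has uncountable image~\cite[Section~5]{IM19}. By the five-term sequence, there are $g,h\in\gamma_\omega(E^\Z(F))$ whose images in $H_1(N;\Q)$ are linearly independent. The assignment $x\mapsto g$, $y\mapsto h$ defines compatible endomorphisms $\theta$ of $E^\Z(F)$ and $\theta_\Q$ of $E^\Q(F)$. Their images lie in the local subgroups $\gamma_\omega(E^\Z(F))$ and $N$. By the observation, $\theta_\Q$ is injective.

Put $U_0=E^\Z(F)$ and $U_{n+1}=\gamma_\omega(U_n)$. Then $\theta^n(U_0)\subset U_n$. We check that $U_n\subset\gamma_{\omega^n}(U_0)$. Suppose that $[U_n,\gamma_\alpha(U_0)]\subset\gamma_{\alpha+\omega^n}(U_0)$ for all $\alpha$, as is true for $n=0$. The three subgroups lemma gives
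\[
[\gamma_j(U_n),\gamma_\alpha(U_0)]\subset\gamma_{\alpha+\omega^nj}(U_0)\qquad(1\le j<\omega).
\]
Letting $j$ grow gives the same hypothesis for $n+1$. Taking $\alpha=1$ gives $U_{n+1}\subset\gamma_{\omega^{n+1}}(U_0)$.

Finally, choose $F\to G$ injective on $H_1(-;\Q)$. The image of $\theta^n(x)$ in $E$ lies in $\gamma_{\omega^n}(E)\subset\gamma^R_{\omega^n}(E)$. Its further image in $E^\Q(G)$ is that of $\theta_\Q^n(x)\ne1$. This is non-trivial, because $E^\Q(F)\to E^\Q(G)$ is injective by the observation. This proves (2).
\end{proof}

\end{document}
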